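# An equivariant Madsen–Weiss theorem with optimal stability slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a $G$–equivariant Madsen–Weiss theorem for every finite group $G$. It describes the integral homology of the moduli space of an oriented $G$–surface, in terms of a genuine Madsen–Tillmann $G$–spectrum, in degrees up to $\frac13\big(2g-(|G|+1)(|G|+2)\big)$, where $g$ is the genus of the quotient. The slope $2/3$ is independent of $G$ and is optimal; the previously known stability slope was $1/(|G|+2)$. The main new ingredient is a connectivity theorem for arc complexes with prescribed monodromy. We deduce a localisation formula for the Bredon homology of the equivariant infinite loop space, and a conjecture of Landesman–Levy on moduli of $G$–covers.

**Contents.** 1. Introduction · 2. Some preliminaries · 3. The main theorem · 4. Final remarks · A. Separating the singular orbits

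## 1 Introduction

Two theorems determine the low–degree homology of the moduli space of genus $g$ surfaces. Harer's theorem [Har85], as improved in [Bol12, RW16], says that it is independent of $g$ in degrees up to about $2g/3$. The Madsen–Weiss theorem [MW07] identifies the stable value with the homology of $\Omega^\infty_0\mathrm{MTSO}(2)$. The latter can be proved by computing the classifying space of a cobordism category [GMTW09] and applying a group–completion theorem.

For a finite group $G$, Galatius and Szűcs [GS21] computed the classifying space of the equivariant cobordism category. Hilman [Hil23] proved an equivariant group–completion theorem, intended as an ingredient of an equivariant Madsen–Weiss programme. The goal of that programme is the homology of the moduli spaces of $G$–manifolds themselves. In this article we reach it for oriented surfaces, for all finite groups, and with the same slope as in the absence of symmetry.

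**Convention 1.1.** Categories are $\infty$–categories, and $|\mathcal D|$ is the classifying space of $\mathcal D$. Fibres, pullbacks and colimits are taken in the homotopical sense. Homology is integral unless stated otherwise. A map is *homologically $d$–connected* if its relative homology vanishes in degrees $\le d$.

**Notation 1.2.** A *$G$–surface* is a compact oriented surface $W$ with an orientation–preserving smooth $G$–action which is free outside finitely many interior points. For connected $W$ this just means that the action is faithful. We write $\mathrm{Diff}^G(W)$ for the group of orientation–preserving equivariant diffeomorphisms fixing the boundary.

The stabiliser of a point in a nonfree, or *singular*, orbit has a preferred generator, the one acting by the smallest positive rotation. Its conjugacy class $\gamma\neq\{1\}$ is the *type* of the orbit. We write $p_\gamma$ for the number of singular orbits of type $\gamma$, and $g$ for the genus of $W/G$.

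Let $\mathrm{MT}_G$ be the genuine $G$–spectrum which is the Thom spectrum of $-V$, where $V$ is the universal oriented equivariant plane bundle whose stabilisers act faithfully on the fibres. Its underlying spectrum is $\mathrm{MTSO}(2)$. Finally, put
$$c_G=(|G|+1)(|G|+2).$$

The main result, Theorem 3.1, allows any boundary and any number of singular orbits. Here are two consequences which are quicker to state. They are proved at the end of §3.

**Theorem 1.3.** *Let $W$ be a closed connected $G$–surface, and suppose that $3k\le 2g-c_G$.*

*(i) If the action is free, then*
$$H_k\big(B\mathrm{Diff}^G(W)\big)\cong H_k\big(\Omega^\infty_0(\mathrm{MTSO}(2)\otimes BG_+)\big).$$

*(ii) If $p_\gamma\ge 3k+4$ for every nontrivial conjugacy class $\gamma$, then*
$$H_k\big(B\mathrm{Diff}^G(W)\big)\cong H_k\big(\Omega^\infty_0(\mathrm{MT}_G)^G\big).$$

For the second statement, let $\mathcal M$ be the moduli $G$–space of connected surfaces with boundary $G\times S^1$. Its $H$–fixed points classify connected $H$–surfaces with this boundary. Let $K$ be any connected $G$–cobordism from $G\times S^1$ to itself which has a quotient of positive genus and a singular orbit of each type. Gluing on $K$ is a self–map of $\mathcal M$.

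**Theorem 1.4.** *For every $H\le G$ and every $G$–Mackey functor $\underline N$, there is an isomorphism of $RO(H)$–graded Bredon homology*
$$H^H_\star(\mathcal M;\underline N)[K^{-1}]\cong H^H_\star(\Omega^\infty \mathrm{MT}_G;\underline N).$$

Let us recall what was known. Stability for the set of components of the moduli space of free actions goes back to Livingston and Dunfield–Thurston [Liv85, DT06]. The theorems on surfaces in a background space [CM09, RW16] assume simple connectivity, and so exclude $BG$. Galatius and Randal-Williams [GRW17] determined the homology in the free case with boundary, but only in the limit $g\to\infty$. We use their theorem.

At finite genus, Putman [Put23] proved stability for free actions whose quotient has one boundary circle. His range is $g\ge(|G|+2)k+2|G|+2$, and for abelian groups $|G|$ can be replaced by the rank. Catanese, Lönne and Perroni [CLP25] proved stability in the presence of branch points and a framed orbit. For closed surfaces, Landesman and Levy [LL25, §11.5] conjectured that, away from $|G|$, each moduli space of connected unramified $G$–covers has the homology of the moduli space of curves in some linear range. Corollary 4.1 proves this with slope $2/3$, and Remark 4.2 shows that no $G$ admits a better slope. In high dimensions, an infinite loop space description under connectivity hypotheses is due to Elis [Eli24].

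The main work is in the stability theorem. The argument of Ellenberg–Venkatesh–Westerland [EVW16] and Putman splits off pieces of the surface until the pigeonhole principle produces one that can be destabilised. This costs about $|G|$ handles in every homological degree. We instead forbid one value of the monodromy at a time. At each such step *two* arcs already force a repetition, so the slope is unchanged and only the additive constant grows (Proposition 3.3). Starting from the disordered arc complex of Harr–Vistrup–Wahl [HVW24], we obtain a highly connected complex of pairs of arcs with equal monodromy.

Such pairs can be braided without changing their monodromy. They therefore make the moduli space a module over a free $\mathbb E_2$–algebra, even when $G$ is nonabelian. We show that the finitely many generators of this algebra of slope less than $2/3$ act nilpotently on relative homology, and this gives stability. Coning off generators of small slope is a technique from [GKRW19, RW24, RW25]. To pass from stability to the theorems above, we close the last boundary circle as in [RW16] and separate the singular orbits as in [Eli24].

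The results that we quote are collected in §2, and §3 contains the main theorem and its proof. In §4 we discuss moduli of covers, optimality and abelianisations. Appendix A proves the form of isotropy separation that we need.

## 2 Some preliminaries

We start with the moduli spaces and the comparison maps.

**Setting 2.1** (The equivariant cobordism category). Let $\mathcal C$ be the two–dimensional cobordism category with $G$–action of [GS21], for the tangential structure $\{\pm1\}\times E\mathcal G$. Here $\mathrm{GL}_2(\mathbb R)$ acts on $\{\pm1\}$ by the sign of the determinant, and $\mathcal G$ is the family of graphs of injective homomorphisms from subgroups of $G$ to $\mathrm{GL}_2^+(\mathbb R)$.

The objects of the fixed category $\mathcal C^G$ are closed oriented $1$–manifolds with a free orientation–preserving action. Its mapping spaces are the spaces $\coprod_W B\mathrm{Diff}^G(W)$, where $W$ runs over the $G$–surfaces with the given boundary. The same description applies to each subgroup of $G$. The main theorem of [GS21], in its version with tangential structures, gives an equivalence of $G$–spaces
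$$\Omega|\mathcal C|\simeq\Omega^\infty\mathrm{MT}_G .$$

Let $\mathcal F\subseteq\mathcal C^G$ be the subcategory of free cobordisms. Passing to quotients identifies it with the cobordism category of oriented surfaces with a map to $BG$. Hence $\Omega|\mathcal F|\simeq\Omega^\infty(\mathrm{MTSO}(2)\otimes BG_+)$ by [GMTW09].

**Construction 2.2** (The comparison square). Let $P$ be an object of $\mathcal C^G$ such that $P/G$ has $r$ components. For $\mathbf p=(p_\gamma)_\gamma$, let $\mathcal M_{g,\mathbf p}(P)\subseteq\mathcal C^G(\emptyset,P)$ be the space of connected $G$–surfaces with invariants $g$ and $\mathbf p$. It need not be connected. In the free case we write $\mathcal N_g(P)=\mathcal M_{g,0}(P)$.

Write $\Omega_P|\mathcal C^G|$ for the space of paths from $\emptyset$ to $P$. The number $\chi(W/G)$ is additive under composition, so it defines a locally constant function on this space. Its values are congruent to $r$ modulo $2$. For $g\in\mathbb Z$, let $\Omega_{P,g}|\mathcal C^G|$ be the part where it equals $2-2g-r$. We use the same notation for $\mathcal F$.

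The singular points of a $G$–surface, with their oriented tangent planes, define a point of the monoid
$$\mathcal P=\coprod_{\mathbf p}\mathcal P_{\mathbf p},\qquad \mathcal P_{\mathbf p}=\prod_\gamma (BN_\gamma)^{p_\gamma}_{h\Sigma_{p_\gamma}} .$$
Here $N_\gamma$ is the automorphism group of the oriented plane bundle over one orbit of type $\gamma$. This defines a functor from $\mathcal C^G$ to the one–object category $B\mathcal P$. Writing $\mathcal P^{\mathrm{gp}}=\Omega|B\mathcal P|$, and sending a morphism to the path that it defines, we get a commuting square
$$\begin{array}{ccc}\mathcal M_{g,\mathbf p}(P)&\longrightarrow&\Omega_{P,g}|\mathcal C^G|\\ \downarrow&&\downarrow\\ \mathcal P_{\mathbf p}&\longrightarrow&\mathcal P^{\mathrm{gp}}.\end{array}\tag{1}$$

If $P\ne\emptyset$, there is also a stabilisation map $s\colon\mathcal N_{g-1}(P)\to\mathcal N_g(P)$. On quotients it takes the boundary connected sum with a one–holed torus carrying the trivial $G$–bundle.

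**Recollections 2.3.** We use two results of group–completion type.

(a) If $P\neq\emptyset$, the map $\operatorname{colim}_j\mathcal N_{g+j}(P)\to\Omega_{P,g}|\mathcal F|$ is a homology equivalence. This is [GRW17, Thm. 1.5] for the tangential structure $B\mathrm{SO}(2)\times BG$. That theorem concerns surfaces whose structure map is $1$–connected, which here means that the $G$–cover is connected. If $P$ bounds no free $G$–surface, both sides are empty.

(b) If $Y$ is connected, the map $Y^n_{h\Sigma_n}\to\Omega^\infty_n\Sigma^\infty_+Y$ has vanishing relative homology in degrees $\le (n-1)/3$, for every local system on the target. This follows from stability with abelian coefficients for labelled configuration spaces [Kra19], and the acyclicity of the group–completion map [RW13].

Next we turn to arcs, which we always draw on the quotient surface.

**Setting 2.4** (Disordered arcs). A *marked surface* is a compact connected oriented surface $S$ with two disjoint intervals $I_0,I_1\subset\partial S$ and a principal $G$–bundle trivialised over $I_0\sqcup I_1$. Its *size* is
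$$n(S)=\begin{cases}2\,\mathrm{genus}(S)&\text{if $I_0,I_1$ lie on the same boundary circle,}\\ 2\,\mathrm{genus}(S)+1&\text{otherwise.}\end{cases}$$
Parallel transport gives each arc from $I_0$ to $I_1$ a *label* in $G$.

Orient both intervals as parts of $\partial S$. A *system* is an isotopy class of finite collections of disjoint arcs from $I_0$ to $I_1$ which have connected complement and which occur in the same order along $I_0$ and along $I_1$. Endpoints may slide within the intervals during an isotopy. We always list the arcs in this order.

The nonempty systems are the simplices of the *disordered arc complex*. By [HVW24, Thm. B] it is $\frac{n(S)-4}{3}$–connected. Thus, if $D(S)$ is its augmented chain complex, graded by the number of arcs, then
$$H_dD(S)=0\qquad\text{for } n(S)\ge 3d+1.\tag{2}$$

**Observation 2.5** (Cutting). Let $\alpha$ be a system consisting of one arc, with label $x$. It divides each $I_i$ into an initial part $I_i^-$ and a final part $I_i^+$. In the surface $S_\alpha$ obtained by cutting along $\alpha$, the paths
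$$I_0^-\cdot\alpha\cdot I_1^+\qquad\text{and}\qquad I_1^-\cdot\alpha^{-1}\cdot I_0^+$$
are boundary intervals. We mark $S_\alpha$ by these, extending the trivialisations from $I_0^-$ and $I_1^-$.

If the old intervals lie on one circle, the genus drops by one and the new intervals lie on different circles. Otherwise the genus is unchanged and the new intervals lie on one circle. In both cases $n(S_\alpha)=n(S)-1$. Arcs before $\alpha$ keep their labels. An arc after $\alpha$ is reversed, and its label changes from $y$ to $xy^{-1}x$.

By iterating, a system $\kappa$ of $j$ arcs gives a marked surface $S_\kappa$ of size $n(S)-j$. Systems of the form $(\tau,\kappa,\tau')$ in $S$ correspond bijectively to systems in $S_\kappa$ divided into an initial part $\tau$ and a final part $\tau'$. The labels of $\tau$ are unchanged, and those of $\tau'$ are changed by a permutation of $G$ which depends only on $\kappa$.

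Finally, we need a little algebra.

**Recollections 2.6** (A free $\mathbb E_2$–algebra). Let $\mathsf A$ be the free $\mathbb E_2$–space on the set $G$. It is the space of finite configurations of points in a square, each coloured by an element of $G$. Fix a prime field $\mathbb F$ and let $A=C_*(\mathsf A;\mathbb F)$. We grade it by the number of points, which we call the *weight*, and write $H_{g,d}$ for homology of weight $g$ and degree $d$.

The group $H_{1,0}(A)$ has a basis $\{u_x\}_{x\in G}$. The group $H_{2,1}(A)$ has a basis $\{z_{xy}\}$ indexed by unordered pairs of colours. Here $z_{xx}$ is the half twist, and $z_{xy}$ for $x\neq y$ is the full twist. There are $q=\binom{|G|+1}{2}$ of these classes.

By F. Cohen's calculation [CLM76], $H_{*,*}(A)$ is a free graded–commutative algebra, which means a polynomial algebra in characteristic $2$. Its generators have bidegrees $(g,g-1)$ or, in odd characteristic $p$, bidegrees $(g,g-2)$ with $g\ge 2p$. So the $u_x$ and $z_{xy}$ are generators, and *all other generators satisfy $2g\le 3d$.*

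Since $A$ is an $\mathbb E_2$–algebra, graded right $A$–modules form a monoidal stable category under $\otimes_A$, with unit $A$ [Lur17]. A class $w\in H_{*,*}(A)$ is a graded endomorphism of the unit. For a module $L$ we put $L/w=L\otimes_AA/w$. It is the cofibre of a graded module endomorphism of $L$ which induces multiplication by $\pm w$ on homology.

## 3 The main theorem

**Theorem 3.1.** *Let $G$ be a finite group and $P$ an object of $\mathcal C^G$.*

*(i) If $P\ne\emptyset$, then $H_d\big(\mathcal N_g(P),\mathcal N_{g-1}(P)\big)=0$ whenever $2g\ge 3d+c_G-1$.*

*(ii) For any $P$ and $\mathbf p$, the map*
$$\mathcal M_{g,\mathbf p}(P)\longrightarrow \mathcal P_{\mathbf p}\times_{\mathcal P^{\mathrm{gp}}}\Omega_{P,g}|\mathcal C^G|$$
*induced by (1) is homologically $(k+1)$–connected whenever $3k\le 2g-c_G$. In particular, it is then an isomorphism on $H_k$.*

We begin the proof of part (i) with the connectivity theorem.

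**Notation 3.2.** A *pair* in a marked surface $S$ is a system of two arcs with equal labels. Let $X\subseteq G$ be a subset. An *$X$–word* of length $d$ is a system divided into $d$ consecutive *letters*, each of which is either a pair or a single arc with label in $X$. There is no condition on the common label of a pair. The word is *sorted* if all its pairs come before all its single arcs.

Let $C^{\mathrm{all}}(S;X)$ be the chain complex which is free in degree $d\geq 0$ on the $X$–words of length $d$. Its differential is the alternating sum of the deletions of one letter. Let $C(S;X)$ be the subcomplex spanned by the sorted words.

**Proposition 3.3.** *We have $H_dC(S;X)=0$ whenever $n(S)\ge 3d+1+|G\smallsetminus X|$.*

*Proof.* Put $a=1+|G\smallsetminus X|$ and $n=n(S)$. We argue by induction on $a$, and for fixed $a$ by induction on $d$. Each stage treats all marked surfaces and all subsets of the given cardinality together. The claim is vacuous for $d<0$.

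Suppose that $X=G$, and filter $C(S;G)$ by the number of pairs. By Observation 2.5, the $j$-th graded piece is a sum of complexes $D(S_\kappa)[j]$, where $\kappa$ has $2j$ arcs. If $n\ge 3d+1$, then $n-2j\ge 3(d-j)+1$, and the claim follows from (2).

Now let $X\neq G$. Choose $x\notin X$ and put $X'=X\cup\{x\}$. For a system $\kappa$, we regard $C(S_\kappa;X)$ as the subcomplex of $C(S;X)$ spanned by the words which can be followed by $\kappa$.

*Step 1. If $n\ge 3d+a-1$, then $H_dC(S;X)$ is generated by the images of the groups $H_dC(S_\alpha;X)$, where $\alpha$ runs over the single arcs with label $x$.*

Let $T$ be the complex with basis the triples $(\tau,\mu,\kappa)$ whose concatenation is a system, where

- $\tau$ is a sequence of pairs,
- $\mu$ is a sequence of single arcs with labels in $X$,
- $\kappa$ is a sequence of single arcs with labels in $X'$.

The division between $\mu$ and $\kappa$ is part of the data. As before, the degree is the number of letters and the differential deletes one letter.

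First filter $T$ by the length $j$ of $\mu$. By Observation 2.5, the graded pieces are sums of complexes $C(S_\mu;X'')[j]$ with $|X''|=|X'|$. We have $n-j\ge 3(d-j)+a-1$, so the induction on $a$ gives $H_dT=0$.

Next filter $T$ by the length of $\kappa$. This gives a spectral sequence
$$E^1_{j,i}=\bigoplus_{|\kappa|=j}H_iC(S_\kappa;X)\ \Longrightarrow\ H_{i+j}T,\qquad E^1_{0,d}=H_dC(S;X).$$
The differentials into position $(0,d)$ start at the positions $(j,d-j+1)$. For $j\ge2$ we have
$$n-j\ \ge\ 3d+a-1-j\ \ge\ 3(d-j+1)+a,$$
so these groups vanish by the induction on $d$. Since $H_dT=0$, the differential $E^1_{1,d}\to E^1_{0,d}$ is onto.

Up to sign, this differential is induced by the inclusions $C(S_\alpha;X)\subseteq C(S;X)$, where $\alpha$ has label in $X'$. If the label lies in $X$, appending the letter $\alpha$ gives a null–homotopy of the inclusion. Only the arcs with label $x$ remain, which proves Step 1.

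*Step 2. If $n\ge 3d+a$, then $H_dC(S;X)\to H_dC^{\mathrm{all}}(S;X)$ is zero.*

Step 1 applies both to $S$ and to each $S_\alpha$. So $H_dC(S;X)$ is generated by classes coming from subcomplexes $C(S_{(\beta,\alpha)};X)$, where $\beta$ and $\alpha$ both have label $x$. The system $(\beta,\alpha)$ is a pair. Appending it as a letter gives a null–homotopy of the inclusion of this subcomplex into $C^{\mathrm{all}}(S;X)$.

*Step 3. If $n\ge 3d+a$, then the same map is injective.*

An unsorted word can be written uniquely as $(\tau,\kappa,\tau')$, where $\tau$ consists of pairs, $\tau'$ consists of single arcs, and $\kappa$ starts with a single arc and ends with a pair. Call $\kappa$ its *core*. Deleting a letter of $\tau$ or $\tau'$ preserves the core. Deleting a letter of $\kappa$ gives a word which is sorted or has a shorter core.

We may therefore filter $C^{\mathrm{all}}(S;X)/C(S;X)$ by the length $j\ge2$ of the core. By Observation 2.5, the graded pieces are sums of complexes $C(S_\kappa;X'')[j]$ with $|X''|=|X|$. A core of length $j$ has at most $2j-1$ arcs, so
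$$n(S_\kappa)\ \ge\ 3d+a-2j+1\ \ge\ 3(d+1-j)+a .$$
Since $d+1-j<d$, the induction on $d$ shows that the quotient has no homology in degree $d+1$. This proves Step 3.

Steps 2 and 3 together give the proposition. $\square$

We only need the case $X=\emptyset$, in which every letter is a pair. To use it, we interpret pairs in terms of an action of $\mathsf A$.

**Construction 3.4** (Adding tubes). Fix $P\ne\emptyset$. Let $\mathsf M=\coprod_g\mathsf M_g$ be the moduli space of connected oriented surfaces $S$ with boundary $P/G$, equipped with a principal $G$–bundle extending $P$. The total space of the bundle is now allowed to be disconnected. Let $\mathsf R=\coprod_g\mathsf R_g$ be the analogous space for surfaces with one boundary circle, over which the bundle is trivialised. We grade both by genus.

These spaces are $1$–types. A loop in them is a mapping class which preserves the bundle up to isomorphism relative to the boundary. Gluing surfaces into little discs makes $\mathsf R$ an $\mathbb E_2$–space, so its homology is graded–commutative. We write $s\in H_{1,0}(\mathsf R)$ for the class of the torus with the trivial bundle.

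Choose disjoint intervals $J',J$ on the circle of $P/G$ used for stabilisation, and trivialise $P$ over them. Boundary connected sum along $J$ makes $\mathsf M$ a right $\mathsf R$–module. Stabilisation along $J'$ is a map of right modules $s\colon\mathsf M\to\mathsf M$. Two disjoint subintervals $I_0,I_1\subset J$ make each $S\in\mathsf M_g$ a marked surface of size $2g$.

Given a coloured configuration in the square, replace each point by two nearby points, displaced in a fixed direction. Form the double cover of the square branched at all these points. It consists of two sheets, joined by one tube for each original point. Give it the $G$–bundle which is trivial on both sheets and has transition element $x$ across each tube of colour $x$.

Now glue the left sides of the two sheets to $I_0$ and $I_1$, and take their right sides as the new marked intervals. The new interval $J$ runs around the free sides of both sheets, so the bundle is again trivialised over it. The genus increases by the number of tubes.

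Placing squares side by side corresponds to iterating this operation, and the operation only affects a collar of $J$. We have therefore defined a weight–preserving map of $\mathbb E_1$–spaces $\mathsf A\to\mathsf R$, through which $\mathsf A$ acts on $\mathsf M$. We will not need any compatibility with the $\mathbb E_2$–structures. Write $M=C_*(\mathsf M;\mathbb F)$ for the resulting right $A$–module, and $M/s$ for the cofibre of $s$.

**Lemma 3.5.** *Both $M\otimes_A\mathbb F$ and $(M/s)\otimes_A\mathbb F$ have vanishing $H_{g,d}$ for $2g\ge 3d+|G|+1$.*

*Proof.* We identify the tensor product with a complex of arcs, as in [RW24]. For $j\ge0$, let $\mathsf A^{(j)}$ be the space of coloured configurations together with an isotopy class of $j$ disjoint arcs joining the right side of the square to distinct points. Forgetting arcs makes $\mathsf A^{(\bullet)}$ an augmented semisimplicial left $\mathsf A$–module, in which $\mathsf A^{(j)}\simeq \mathsf A\times G^j$ is free. For a nonempty configuration the complex of such arcs is contractible [HV17, §3]. Hence the total complex of $C_*(\mathsf A^{(\bullet)};\mathbb F)$ is the left $A$–module $\mathbb F$.

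Similarly, let $\mathsf M^{(j)}$ be the space of surfaces in $\mathsf M$ together with a word of $j$ pairs. Cutting along the word and recording its labels gives an equivalence $\mathsf M^{(j)}\simeq\mathsf M\times G^j$. Indeed, cutting along a pair $(\beta,\alpha)$ inserts the paths $\beta\alpha^{-1}$ and $\beta^{-1}\alpha$ into $J$. Both have trivial monodromy, so the boundary condition is unchanged. The inverse equivalence attaches $j$ tubes.

Under the cabling used in Construction 3.4, an arc to a point of colour $x$ becomes two parallel arcs to two branch points. Their preimages in the double cover form a pair with label $x$. We obtain maps
$$\mathsf M\otimes_{\mathsf A}\mathsf A^{(j)}\longrightarrow\mathsf M^{(j)}$$
which commute with forgetting arcs. They are equivalences, since both sides are identified with $\mathsf M\times G^j$ by attaching tubes.

Thus the weight $g$ part of $M\otimes_A\mathbb F$ is the colimit over $S\in\mathsf M_g$ of the complexes $C(S;\emptyset)\otimes\mathbb F$. Colimits preserve connectivity, so Proposition 3.3 gives the claim for $M$. The claim for $M/s$ follows from the long exact sequence, because the inequality for $(g,d)$ implies the one for $(g-1,d-1)$. $\square$

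**Lemma 3.6.** *The classes $u_x$ and $z_{xy}$ act nilpotently on $H_{*,*}(M/s)$.*

*Proof.* A torus with the trivial bundle can be slid along a collar from $J$ to $J'$. So on $H_{*,*}(M)$, right multiplication by $s$ agrees with stabilisation. The right $H_{*,*}(\mathsf R;\mathbb F)$–module $H_{*,*}(M/s)$ is an extension of the kernel of this map by its cokernel, and is therefore killed by $s^2$. It suffices to show that our classes are nilpotent in the graded–commutative ring $H_{*,*}(\mathsf R;\mathbb F)/(s^2)$.

First let $e$ be the class of any point of $\mathsf R_1$. The monodromy of this torus is given by two commuting elements, because it is trivial on the boundary. Hence the monodromy of the genus $4$ surface $e^4$ factors through a homomorphism from its first homology to $\mathbb Z^2$. After a change of symplectic basis, a homomorphism to $\mathbb Z$ vanishes on all handles but one. Apply this twice, and realise the change of basis by a mapping class. We find that $e^4$ is divisible by $s^2$. This deals with the $u_x$, and shows that every element of the ideal generated by $H_{1,0}$ is nilpotent modulo $s^2$.

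Next, let $c$ be a nonseparating curve with trivial monodromy on a surface in $\mathsf R_2$. The Dehn twist $T_c$ is a loop in $\mathsf R_2$. A one–holed torus containing $c$ has trivial boundary monodromy, since this is a commutator with the monodromy of $c$. So the surface is a product of two points of $\mathsf R_1$, with $c$ lying in the first. The class of $T_c$ therefore lies in the ideal generated by $H_{1,0}$.

It remains to write $z_{xy}$ as a sum of such classes. Let $b_1,b_2,b_3$ be the standard generators of the braid group of the four branch points. They lift to twists about a chain of curves $c_1,c_2,c_3$. The curves $c_1$ and $c_3$ are the cores of the two tubes, and have trivial monodromy.

If $x=y$, then $z_{xx}$ becomes the braid $b_2b_1b_3b_2$. The curve $c_2$ passes through the two tubes in opposite directions, so its monodromy is $xx^{-1}=1$.

If $x\ne y$, then $z_{xy}$ becomes $(b_1b_2b_3)^4b_1^{-2}b_3^{-2}$. The full twist $(b_1b_2b_3)^4$ lifts to $T_cT_{c'}$, where $c$ and $c'$ surround both tubes, one in each sheet. The bundle is trivial on each sheet, so these curves have trivial monodromy. They are nonseparating because the sheets are also joined through the collar of $J$. $\square$

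The next lemma turns these two facts into a vanishing line.

**Lemma 3.7.** *Let $L$ be a nonnegatively graded right $A$–module such that the classes $u_x$ and $z_{xy}$ act nilpotently on its homology. If $H_{g,d}(L\otimes_A\mathbb F)=0$ for $2g\ge 3d+a$, then $H_{g,d}(L)=0$ for $2g\ge 3d+a+|G|^2+2|G|$.*

*Proof.* Say that a module *has bound $b$* if its $H_{g,d}$ vanishes for $2g\ge 3d+b$.

Let $w$ be a class of bidegree $(g_w,d_w)$ with $\epsilon=2g_w-3d_w>0$. Suppose that it acts nilpotently on the homology of a module $L'$, and that $L'/w$ has bound $b$. The exact sequence
$$H_{g+g_w,\,d+d_w+1}(L'/w)\longrightarrow H_{g,d}(L')\xrightarrow{\ w\ }H_{g+g_w,\,d+d_w}(L')$$
shows that $w$ is injective in the region $2g\ge 3d+b+3-\epsilon$. Multiplication by $w$ preserves this region and is nilpotent, so the homology vanishes there. Thus $L'$ has bound $b+1$ if $w=u_x$, and bound $b+2$ if $w=z_{xy}$.

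Now list classes $w_1,\dots,w_m$ as follows. In characteristic $2$ take all the $u_x$ and all the $z_{xy}$, and otherwise take only the $u_x$. These are polynomial generators of $H_{*,*}(A)$, so the homology of
$$Q=A/w_1\otimes_A\cdots\otimes_AA/w_m$$
is the free graded–commutative algebra on the remaining generators. By Recollections 2.6, in characteristic $2$ it is concentrated in the region $2g\le 3d$. In other characteristics the $q$ classes $z_{xy}$ are exterior, so it is concentrated in the region $2g\le 3d+q$.

Filter $Q$ by weight. Each graded piece is concentrated in one weight, and so is a sum of shifts of the module $\mathbb F$. It follows that $L\otimes_AQ=L/w_1/\cdots/w_m$ has bound $a$ in characteristic $2$, and bound $a+q$ otherwise.

Each intermediate module $L/w_1/\cdots/w_{i-1}$ is a finite iterated extension of shifts of $L$, so $w_i$ acts nilpotently on its homology. We can therefore remove $w_m,\dots,w_1$ in turn, using the second paragraph. We find that $L$ has bound $a+|G|+2q$ in characteristic $2$, and bound $a+|G|+q$ otherwise. Finally, $|G|+2q=|G|^2+2|G|$. $\square$

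*Proof of Theorem 3.1 (i).* By Lemmas 3.5 and 3.6, we may apply Lemma 3.7 to $L=M/s$ with $a=|G|+1$. This gives
$$H_d(\mathsf M_g,\mathsf M_{g-1};\mathbb F)=0\qquad\text{for }2g\ge 3d+|G|^2+3|G|+1=3d+c_G-1 .$$
Each $\mathsf M_g$ is a finite cover of the classifying space of a mapping class group, so it has finitely generated homology. As $\mathbb F$ was an arbitrary prime field, the same vanishing holds integrally.

Adding a torus with the trivial bundle does not change the number of components of the $G$–cover. Hence $H_d(\mathcal N_g(P),\mathcal N_{g-1}(P))$ is a direct summand of $H_d(\mathsf M_g,\mathsf M_{g-1})$. $\square$

The range in part (i) does not depend on $P$. We use this twice in the proof of part (ii).

*Proof of Theorem 3.1 (ii).* Let $3k\le 2g-c_G$. We first show that
$$\mathcal N_g(P)\longrightarrow\Omega_{P,g}|\mathcal F|\tag{3}$$
is homologically $(k+1)$–connected for every $P$.

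If $P\ne\emptyset$, note that $2(g+1)\ge 3(k+1)+c_G-1$. By part (i), all the stabilisation maps from $\mathcal N_g(P)$ onwards are homologically $(k+1)$–connected. The claim follows from Recollections 2.3 (a).

If $P=\emptyset$, let $Z_j$ be the space of surfaces $W\in\mathcal N_g(\emptyset)$ together with $j+1$ distinct ordered points of $W/G$. This is a semisimplicial space whose realisation is equivalent to $\mathcal N_g(\emptyset)$. Indeed, for any finite set of points of a surface there is a point distinct from all of them, so [GRW14, Thm. 6.2] applies.

Put $B=B\mathrm{SO}(2)\times BG$. Recording the tangent plane and the fibre of the bundle at each point gives a semisimplicial map
$$Z_j\longrightarrow B^{j+1}\times\Omega_{\emptyset,g}|\mathcal F| .$$
Its realisation is (3), since the realisation of $B^{\bullet+1}$ is contractible. On fibres over $B^{j+1}$, it is the map (3) for the boundary $\coprod_{j+1}G\times S^1$, followed by the equivalence of path spaces given by gluing in discs. By the case already proved and the Serre spectral sequence, it is homologically $(k+1)$–connected for every $j$. The same then holds for its realisation.

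Now let $\mathbf p$ be arbitrary. The map in the theorem is a map over $\mathcal P_{\mathbf p}$. By Corollary A.3, on each fibre it is an instance of (3). The Serre spectral sequence finishes the proof. $\square$

We can now deduce the statements in the introduction.

*Proof of Theorem 1.3.* The space $B\mathrm{Diff}^G(W)$ is a component of $\mathcal M_{g,\mathbf p}(\emptyset)$, and all components of a loop space are equivalent. Part (i) is therefore the statement about (3), combined with Setting 2.1.

For part (ii), apply Recollections 2.3 (b) to one factor of $\mathcal P_{\mathbf p}$ at a time. It shows that the map from $\mathcal P_{\mathbf p}$ to the corresponding component of $\mathcal P^{\mathrm{gp}}$ has no relative homology in degrees $\le k+1$, for any local coefficients on the target. By the Serre spectral sequence, every base change of this map is homologically $(k+1)$–connected. Together with Theorem 3.1 (ii), this shows:

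$(*)$ *If $3k\le 2g-c_G$ and all $p_\gamma\ge 3k+4$, then the top map of (1) is homologically $(k+1)$–connected as a map to the union of the components with invariants $(g,\mathbf p)$.*

This holds for every $P$. Now take $P=\emptyset$ and use Setting 2.1. $\square$

*Proof of Theorem 1.4.* Let $P=G\times S^1$. The $G$–space $\mathcal M$ is the space of connected cobordisms in $\mathcal C(\emptyset,P)$. The null–bordism $G\times D^2$ identifies $\Omega_P|\mathcal C|$ with $\Omega^\infty\mathrm{MT}_G$, and concatenation with $K$ is a self–equivalence of this $G$–space. We thus get a $G$–map
$$\operatorname{colim}\big(\mathcal M\xrightarrow{K}\mathcal M\xrightarrow{K}\cdots\big)\longrightarrow\Omega^\infty\mathrm{MT}_G .\tag{4}$$

Let $H\le G$. The surface $K/H$ is a branched cover of $K/G$, so it has positive genus. Every element of $H\smallsetminus\{1\}$ is the preferred generator of the stabiliser of some point of $K$. So, as an $H$–surface, $K$ has a singular orbit of each type. Hence $g$ and all the $p_\gamma$ tend to infinity along the sequence of $H$–fixed points. By $(*)$ for the group $H$, the map (4) is a homology equivalence on $H$–fixed points.

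The geometric $H$–fixed points of $\Sigma^\infty_+Y$ are $\Sigma^\infty_+Y^H$, and geometric fixed points jointly detect equivalences of $G$–spectra. So (4) induces an equivalence of genuine suspension $G$–spectra. The theorem follows by tensoring with the Eilenberg–Mac Lane spectrum of $\underline N$ and taking $\pi^H_\star$, since both operations commute with the colimit. $\square$

## 4 Final remarks

We finish with three topics:

- the comparison with the moduli space of curves, and the optimality of the slope;
- the abelianisations of equivariant mapping class groups;
- examples satisfying the hypotheses of the theorems.

The first result is the conjecture of Landesman and Levy mentioned in the introduction.

**Corollary 4.1.** *Let $Z$ be a component of the moduli stack of connected unramified $G$–covers of complex curves of genus $g$, and let $\mathfrak M_g$ be the moduli stack of curves. If $3k\le 2g-c_G$, then*
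$$H_k\big(Z;\mathbb Z[\tfrac1{|G|}]\big)\longrightarrow H_k\big(\mathfrak M_g;\mathbb Z[\tfrac1{|G|}]\big)$$
*is an isomorphism. In particular, $H^*(Z;\mathbb Q)$ agrees with $\mathbb Q[\kappa_1,\kappa_2,\dots]$ in this range.*

*Proof.* By Teichmüller theory, the map $Z\to\mathfrak M_g$ has the homotopy type of $B\mathrm{Diff}^G(W)\to B\mathrm{Diff}(W/G)$ for a free $G$–surface $W$. The map (3) is compatible with forgetting the $G$–bundle. So, by Theorem 1.3 (i) for $G$ and for the trivial group, it suffices to consider
$$\Omega^\infty_0(\mathrm{MTSO}(2)\otimes BG_+)\longrightarrow\Omega^\infty_0\mathrm{MTSO}(2).$$
This is an isomorphism on $\mathbb Z[1/|G|]$–homology, because $\Sigma^\infty BG$ becomes zero on inverting $|G|$. $\square$

**Remark 4.2** (Optimality). For no group $G$ can the slope $2/3$ be increased, even rationally. By Morita's theorem [Mor03], $\kappa_{\lfloor g/3\rfloor+1}$ is a polynomial in the lower $\kappa$–classes in $H^*(\mathfrak M_g;\mathbb Q)$. This relation pulls back to $Z$, but it does not hold in the cohomology of the infinite loop space. So the comparison map of Theorem 1.3 (i) is not a rational isomorphism in degree $2\lfloor g/3\rfloor+2$.

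Some dependence of the additive constant on $G$ is also necessary in Theorem 3.1, since $\mathcal N_g(\emptyset)$ is empty if $G$ cannot be generated by $2g$ elements. We do not claim that $c_G$ is the best constant, nor that the bound on the $p_\gamma$ in Theorem 1.3 (ii) is sharp.

The primes dividing $|G|$ already contribute in degree one. For cyclic groups of prime order, abelianisations of such groups were studied in [Sat09, Zho26]. We obtain a formula for every $G$ in terms of complex bordism.

**Corollary 4.3.** *Let $W$ be a closed connected free $G$–surface with $2g\ge c_G+3$. Then the abelianisation of $\pi_0\mathrm{Diff}^G(W)$ is $\mathrm{MU}_3(BG)$. It is an extension of $H_3(G)$ by $H_1(G)$.*

*Proof.* By Theorem 1.3 (i), the abelianisation is
$$\pi_1\mathrm{MTSO}(2)\oplus\pi_1\big(\mathrm{MTSO}(2)\otimes \Sigma^\infty BG\big).$$
The first summand is zero, since mapping class groups of large genus are perfect. The complex orientation $\Sigma^2\mathrm{MTSO}(2)\to\mathrm{MU}$ is $3$–connected, so it becomes $4$–connected after tensoring with $\Sigma^\infty BG$. As $\pi_3\mathrm{MU}=0$, the second summand is $\mathrm{MU}_3(BG)$.

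In the Atiyah–Hirzebruch spectral sequence, the terms of total degree $3$ are $H_3(G)$ and $H_1(G;\pi_2\mathrm{MU})=H_1(G)$. The only differential that can affect them is $H_4(G)\to H_1(G)$. It vanishes by naturality: cyclic groups have no $H_4$, and homomorphisms to cyclic groups detect $H_1(G)$. $\square$

**Example 4.4.** Start with a closed surface of genus at least the number of generators of $G$. Give its handles the monodromies $(x_i,1)$, where the $x_i$ generate $G$. This defines a connected free $G$–surface. Inserting two branch points with monodromies $x$ and $x^{-1}$ into a small disc adds singular orbits of the corresponding types. Hence the hypotheses of both parts of Theorem 1.3 can be met for every $G$ and every $k$. Deleting two free orbits of discs from such a branched example of positive genus gives a cobordism $K$ as in Theorem 1.4.

## A Separating the singular orbits

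This appendix identifies the map between the vertical fibres of (1). The underlying idea is Steimle's additivity theorem for cobordism categories [Ste21], which was applied to isotropy separation by Elis [Eli24]. For isolated singular points the argument is short, so we include it.

For $\xi\in\mathcal P$, let $D(\xi)$ be the disc bundle of the corresponding plane bundle over a finite $G$–set. It is a $G$–surface, and the action on its boundary $S(\xi)$ is free. We write $\overline{S}(\xi)$ for the boundary with the opposite orientation.

**Lemma A.1.** *Gluing in $D(\xi)$ identifies each of $\mathcal F(P\sqcup S(\xi),P')$ and $\mathcal F(P,P'\sqcup\overline S(\xi))$ with the fibre of $\mathcal C^G(P,P')\to\mathcal P$ over $\xi$.*

*Proof.* The fibre classifies cobordisms $W$ together with an identification of $\xi$ with the tangent bundle of $W$ along its singular set. By the uniqueness of equivariant tubular neighbourhoods, the space of equivariant embeddings of $D(\xi)$ into the interior of $W$ which induce this identification, up to positive scaling, is contractible. By isotopy extension, cobordisms with such an embedding are classified by their complements. These complements are exactly the free cobordisms with the additional boundary $S(\xi)$, which we may regard as incoming or as outgoing. $\square$

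**Proposition A.2.** *The sequence $|\mathcal F|\to|\mathcal C^G|\to|B\mathcal P|$ is a fibre sequence.*

*Proof.* The only invertible component of $\mathcal P$ is the contractible space $\mathcal P_0$. So the fibre of the functor $\mathcal C^G\to B\mathcal P$ is $\mathcal F$.

Given $P$ and $\xi$, consider the morphism
$$(P\times[0,1])\sqcup D(\xi)\colon P\longrightarrow P\sqcup S(\xi),$$
which lies over $\xi$. It is cocartesian if, for every $P'$, precomposition with it gives a pullback square
$$\begin{array}{ccc}\mathcal C^G(P\sqcup S(\xi),P')&\longrightarrow&\mathcal C^G(P,P')\\ \downarrow&&\downarrow\\ \mathcal P&\xrightarrow{\ \xi\sqcup-\ }&\mathcal P .\end{array}$$
This holds because Lemma A.1 compatibly identifies the fibres over $\xi'$ and over $\xi\sqcup\xi'$ with $\mathcal F(P\sqcup S(\xi)\sqcup S(\xi'),P')$. In the same way, this surface is a cartesian morphism when read as $P\sqcup\overline S(\xi)\to P$.

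The functor is thus both a cocartesian and a cartesian fibration. Each cocartesian transport functor $\mathcal F\to\mathcal F$ then has a right adjoint, and so induces an equivalence of classifying spaces. Quillen's Theorem B gives the result. $\square$

**Corollary A.3.** *For $\xi\in\mathcal P_{\mathbf p}$, the map between the vertical fibres of (1) over $\xi$ is equivalent to*
$$\mathcal N_g\big(P\sqcup\overline S(\xi)\big)\longrightarrow\Omega_{P\sqcup\overline S(\xi),\,g}|\mathcal F| .$$

*Proof.* Postcompose with the morphism $P\sqcup\overline S(\xi)\to P$ above. On mapping spaces this identifies the left fibre, by Lemma A.1. On path spaces it is an equivalence which covers translation by $\xi$ on $\mathcal P^{\mathrm{gp}}$, so it identifies the right fibre, by Proposition A.2. The two identifications are compatible, since composition of morphisms corresponds to concatenation of paths. Finally, gluing in discs changes neither the connectedness of a surface nor the genus of its quotient. $\square$
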